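\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=3cm,bottom=3cm,left=2.2cm,right=2.2cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\hA}{\widehat{\mathrm{A}}}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\mob}{mob}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Petrie's conjecture in rank three]
{Localization and Petrie's conjecture for tori of rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Petrie conjectured in 1972 that a homotopy complex projective space
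with a non-trivial smooth circle action has standard Pontryagin classes.
We prove this, in every dimension, for effective actions of a torus of
rank three. Earlier results needed a rank growing linearly with the
dimension. The main step combines localization at each element of the
torus with an extremal argument of Sylvester--Gallai type.
\end{abstract}

\maketitle

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}\label{s0}

For each $n\geq 3$ there are infinitely many closed smooth manifolds
homotopy equivalent to $\CP^n$. By surgery theory, their Pontryagin
classes determine them up to finite ambiguity \cite{Sul}.
Soon after Atiyah and Hirzebruch \cite{AH70} found that the
$\hA$-genus obstructs circle actions on spin manifolds,
Petrie \cite{Pe72} conjectured that on these manifolds a circle action
determines all Pontryagin classes. More precisely, if a homotopy
$\CP^n$, denoted $X$, carries a non-trivial smooth $S^1$-action and $x$
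generates $H^2(X;\Z)$, then one should have
\begin{align}\label{eq:0.1}
p(X)=(1+x^2)^{n+1}.
\end{align}

The conjecture was proved by Dejter \cite{Dej76} for $n=3$ and by
James \cite{Ja85} for $n=4$. Hattori \cite{Ha78} proved it when the
tangential weights are those of a linear action. By work of several
authors, ending with Masuda \cite{Ma81}, it holds when the fixed point set
has at most four components. Dessai \cite{De02} used elliptic genera
to obtain results for $\mathrm{Pin}(2)$-actions. The basic difficulty is
that the tangential weights need not be linear, as Petrie's exotic
actions on $\CP^3$ show \cite{Pe72b}.

Without assumptions on the dimension or on the fixed points,
\eqref{eq:0.1} has been known only for large tori. Petrie \cite{Pe73}
proved it for effective actions of a torus of rank $n$. Dessai and
Wilking \cite{DW04} lowered the required rank to about $n/4$. To our
knowledge this is the best bound in the literature.

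Part of our approach resembles the localization formula of B.~Liu and
X.~Ma for $\eta$-invariants \cite{LM20}. They compare an equivariant
invariant with an expression built from the inverse Euler classes
$\lambda_{-1}(N^*)^{-1}$ of the fixed components. They localize at each
group element separately, and conclude that the discrepancy is a rational
function with integral coefficients whose poles are controlled by the
isotropy. We compare
the inverse Euler classes of $X$ with those of a linear action. Here the
discrepancy is a function already considered by Petrie \cite{Pe72}.
We do not try to show that it is trivial. We show that in rank at least
three it is \emph{the same at all fixed components}, and that this
suffices.

A \emph{cohomology $\CP^n$} is a closed smooth manifold $X$ with
$H^*(X;\Z)=\Z[x]/(x^{n+1})$, $\deg x=2$. All actions are smooth.
Our main result is the following.

\begin{thm}\label{t0.1}
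Let $X$ be a cohomology $\CP^n$. If a torus of rank at least three acts
effectively on $X$, then $p(X)=(1+x^2)^{n+1}$.
\end{thm}

A compact Lie group of rank at most two has dimension at most $14$.
Together with the finiteness statement recalled above, this gives:

\begin{cor}\label{t0.2}
A compact Lie group acting effectively on a cohomology $\CP^n$ that
violates \eqref{eq:0.1} has dimension at most $14$, whatever $n$ is.
For each $n\geq 3$, only finitely many homotopy $\CP^n$'s, up to
diffeomorphism, admit an effective $T^3$-action.
\end{cor}

We do not prove Petrie's conjecture for the circle. For tori of rank two
we obtain only Theorem \ref{t0.4} and Remark \ref{t3.3}.

We now describe the two steps of the proof. Let a torus $T$ with character
lattice $\Lambda$ act effectively on $X$, and lift the action to the line
bundle $L$ with $c_1(L)=x$. The fixed components $F_a$ are indexed by the
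finite set $A\subset\Lambda$ of weights of $L$ at fixed points. This set
and the dimensions of the $F_a$ determine a linear action on $\CP^n$.
The \emph{defect} $\xi_a$ is the normal representation of that linear
action at the component indexed by $a$, minus the normal representation
of $F_a$ in $X$ (Definition \ref{t1.1}).

\begin{thm}[See Theorem \ref{t2.5}]\label{t0.3}
If $T$ has rank at least three, then $\xi_a$ does not depend on $a\in A$.
\end{thm}

It follows easily that the first Pontryagin class of $X$ is standard.
The second step recovers the other classes.

\begin{thm}[See Theorem \ref{t3.2}]\label{t0.4}
If $T$ has rank at least two and $p_1(X)=(n+1)x^2$, then
$p(X)=(1+x^2)^{n+1}$.
\end{thm}

Theorem \ref{t0.3} is proved as follows. Integrality forces a non-zero
defect to contain, along with its longest weight in a given direction,
a weight more than five times shorter. Both weights are differences of
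points of $A$. On the other hand, localization gives congruences between
the defects at different points. Short weights that are congruent modulo
a long vector are equal. This shows that the defect along an affine plane
is constant as soon as one extreme point of $A$ in that plane has defect
in at most one direction. Finally, if there were a plane with non-constant
defect, we would choose one as close as possible to a point of $A$ outside
it, and reach a contradiction. This last device is taken from Kelly's proof
of the Sylvester--Gallai theorem \cite{Co48}; see also Motzkin \cite{Mo51}.
It is the only place where a third dimension is needed.

The polynomiality statements of Section \ref{s1.2} are, for circle
actions, essentially due to Petrie \cite{Pe72}. We include proofs in the
form we need. The proof of Theorem \ref{t0.4} uses K.~Liu's modularity
method \cite{Liu95}, which Dessai \cite{De02} first applied to Petrie's
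conjecture. What we add there is the choice of a suitable circle in $T$.
The core of the paper is Lemma \ref{t1.4} and Section \ref{s2}.

Section \ref{s1} defines the defect and derives its arithmetic
properties. Section \ref{s2} contains the proof of Theorem \ref{t0.3}.
Theorems \ref{t0.4} and \ref{t0.1} are proved in Section \ref{s3}.

\medskip
\textbf{Notation}: We write $\Lambda$ additively, denote by $e^v$ the
character of $v\in\Lambda$, and identify $\Lambda$ with $H^2(BT;\Z)$.
We put $V=\Lambda\otimes\R$ and $r=\dim V$. A sum or product over
$\pm v$ runs over one representative of each pair $\{v,-v\}$, $v\neq0$.
The $d$-th cyclotomic polynomial is $\Phi_d$, the M\"obius function is
$\mob$, and $\log^+=\max(\log,0)$.

\section{The defect of a torus action}\label{s1}

All the topological input for Theorem \ref{t0.3} is collected here.
Section \ref{s1.1} recalls the structure of the fixed point set and
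introduces the defect. In Section \ref{s1.2} we localize at individual
elements of $T$. In Section \ref{s1.3} we deduce that a non-zero defect
contains a short weight.

\subsection{Fixed points and the linear model}\label{s1.1}

Let $X$ be a cohomology $\CP^n$, oriented by $\int_Xx^n=1$, with an
effective action of $T$. The action lifts to $L$ \cite{HY76}. We fix a
lift and write $x_T\in H_T^2(X;\Z)$ for the equivariant first Chern class
of $L$.

We use the classical description of $X^T$
(\cite{Su63}, \cite[Chapter VII]{Br72}, \cite{Pe72}). The weights of $L$
on distinct components of $X^T$ are distinct. Let $A\subset\Lambda$ be the
set of these weights, and let $F_a$ be the component of weight $a$. Then
\begin{align}\label{eq:1.1}
H^*(F_a;\Z)=\Z[x]/(x^{n_a}),\qquad x_T|_{F_a}=x+a,\qquad
\sum_{a\in A}n_a=n+1,
\end{align}
where $x$ also denotes the restriction of $x$. Put $n_a=0$ for
$a\in\Lambda\setminus A$.

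For $0\ne v\in\Lambda$, let $m_a(v)=m_a(-v)$ be the multiplicity of the
weight $v$ in $T_pX\otimes\C$, $p\in F_a$. For the linear action on
$\CP^n$ with the same data $(A,n_a)$, this multiplicity is
$n_{a+v}+n_{a-v}$.

\begin{defn}\label{t1.1}
The \emph{defect} at $a\in A$ is the even, finitely supported function
$\xi_a:\Lambda\to\Z$ given by $\xi_a(0)=0$ and
\begin{align}\label{eq:1.2}
\xi_a(v)=n_{a+v}+n_{a-v}-m_a(v)\qquad (v\neq0).
\end{align}
For $v\neq 0$ we set
\begin{align}\label{eq:1.3}
\mu_a(v)=\sum_{k\geq1}\xi_a(kv).
\end{align}
For primitive $\alpha\in\Lambda$, the restriction of $\xi_a$ to $\Z\alpha$
is denoted by $\xi_a^\alpha$.
\end{defn}

Directly from \eqref{eq:1.2},
\begin{align}\label{eq:1.4}
\xi_a(v)>0\quad\Longrightarrow\quad a+v\in A\ \text{ or }\ a-v\in A.
\end{align}
At a point of $F_a$, the quotient of the $K$-theoretic Euler classes of
the linear and the actual normal representation is, up to a unit of
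$\Z[\Lambda]$, the rational function
\begin{align}\label{eq:1.5}
\psi_a=\prod_{\pm\alpha\ \mathrm{primitive}}\psi_{a,\alpha}(e^\alpha),
\qquad
\psi_{a,\alpha}(z)=\prod_{k\geq1}(z^k-1)^{\xi_a(k\alpha)}
=\prod_{d\geq1}\Phi_d(z)^{\mu_a(d\alpha)}.
\end{align}

\subsection{Localization at one element}\label{s1.2}

\begin{prop}\label{t1.2}
Let $a\in A$ and $0\neq v\in\Lambda$. Then $\mu_a(v)\geq0$.
If $\mu_a(v)=0$ and $b\in A\cap(a+\Z v)$, then $\mu_b(v)=0$ and
\begin{align}\label{eq:1.6}
\sum_{k\in\Z}\xi_a(w+kv)=\sum_{k\in\Z}\xi_b(w+kv)
\qquad\text{for all } w\in\Lambda\setminus\Z v.
\end{align}
\end{prop}

\begin{proof}
The group $H=\ker e^v$ has character group $\Lambda/\Z v$. It is the
product of a torus and a cyclic group, so it has a topological generator
$g$. Let $Y$ be the component of $X^g=X^H$ containing $F_a$. It is a closed
$T$-invariant submanifold, and
\begin{align}\label{eq:1.7}
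\tfrac12\dim Y=n_a-1+\sum_{k\geq1}m_a(kv).
\end{align}
Since $H^3(X;\Z)=0$, the manifold $X$ is spin$^c$, and the action of a
finite cover of $T$ lifts to the spin$^c$ structure. Hence $Y$ is orientable
(\cite[Proposition 6.14]{BGV}, \cite[Lemma 4.1]{LMZ00}).

Put $A_Y=\{c\in A:F_c\subset Y\}$. As $H$ acts on $L|_Y$ by a single
character, $A_Y\subset a+\Z v$. Consider
\[
\omega=(x_T-a)^{n_a-1}\prod_{c\in A_Y\setminus\{a\}}(x_T-c)^{n_c}.
\]
By \eqref{eq:1.1}, $\omega$ vanishes on $F_c$ for
$c\in A_Y\setminus\{a\}$, and it restricts to
$x^{n_a-1}\prod_c(a-c)^{n_c}$ on $F_a$. The localization formula of
Atiyah--Bott and Berline--Vergne \cite[Theorem 7.13]{BGV} therefore gives
\begin{align}\label{eq:1.8}
\int_Y\omega=\pm\frac{\prod_{c\in A_Y\setminus\{a\}}(a-c)^{n_c}}
{\prod_{k\geq1}(kv)^{m_a(kv)}}\neq0 .
\end{align}
The left side lies in $H^*(BT;\Q)$, so $\deg\omega\geq\dim Y$. This says
that $\sum_{c\in A_Y}n_c-1\geq\frac12\dim Y$. With \eqref{eq:1.2} and
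\eqref{eq:1.7} we obtain
\begin{align}\label{eq:1.9}
\mu_a(v)=\sum_{c\in a+\Z v}n_c-1-\tfrac12\dim Y
\geq\sum_{c\in(a+\Z v)\setminus A_Y}n_c\geq 0.
\end{align}

Suppose $\mu_a(v)=0$ and $b\in A\cap(a+\Z v)$. Then $F_b\subset Y$ by
\eqref{eq:1.9}, and the equality in \eqref{eq:1.9} gives
$\mu_b(v)=\mu_a(v)$. Since $Y$ is connected, the representation of $H$ on
$T_pX\otimes\C$ is independent of $p\in Y$. Thus
$\sum_km_a(w+kv)=\sum_km_b(w+kv)$ for $w\notin\Z v$. Also
$\sum_kn_{a\pm(w+kv)}=\sum_kn_{b\pm(w+kv)}$, because $b-a\in\Z v$.
Subtracting gives \eqref{eq:1.6}.
\end{proof}

If $m_a(v)>0$, the inequality $\mu_a(v)\geq0$ shows that a non-zero
multiple of $v$ is a difference of points of $A$. The action is effective,
so such weights $v$ span $V$. Therefore
\begin{align}\label{eq:1.10}
\text{the affine span of $A$ is $V$.}
\end{align}

Proposition \ref{t1.2} says that $\psi_a$ has no pole on $T$.
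We next evaluate it at the identity.

\begin{prop}\label{t1.3}
For $a\in A$ and primitive $\alpha\in\Lambda$, we have
$\psi_{a,\alpha}\in\Z[z]$ and $\psi_{a,\alpha}(1)=1$. In particular
\begin{align}\label{eq:1.11}
\sum_{k\geq1}\xi_a(k\alpha)=0,\qquad
\sum_{k\geq1}\xi_a(k\alpha)\log k=0.
\end{align}
\end{prop}

\begin{proof}
The first assertion follows from \eqref{eq:1.5} and $\mu_a\geq0$.
The class $(x_T-a)^{n_a-1}\prod_{c\neq a}(x_T-c)^{n_c}$ is monic of degree
$n$ in $x_T$, so its integral over $X$ is $1$. Localizing this integral as
in \eqref{eq:1.8}, we find
\[
\pm1=\prod_{\pm v}v^{\xi_a(v)}
=\prod_{\pm\alpha\ \mathrm{primitive}}
\Big(\alpha^{\mu_a(\alpha)}\prod_{k\geq1}k^{\xi_a(k\alpha)}\Big).
\]
All exponents $\mu_a(\alpha)$ are non-negative, so they vanish. This is
the first identity in \eqref{eq:1.11}. It implies that
$\psi_{a,\alpha}(1)=\prod_kk^{\xi_a(k\alpha)}$. These numbers are positive
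integers whose product over $\pm\alpha$ is $1$. Hence each of them equals $1$.
\end{proof}

\subsection{Short weights}\label{s1.3}

The simplest non-trivial function allowed by Proposition \ref{t1.3} is
$\Phi_6(z)=\frac{(z^6-1)(z-1)}{(z^3-1)(z^2-1)}$. Its numerator involves a
weight six times shorter than the longest one. A slightly weaker statement
holds in general.

\begin{lemma}\label{t1.4}
Let $a\in A$ and let $\alpha$ be primitive with $\xi_a^\alpha\neq0$.
Let $M$ be the largest integer with $\xi_a(M\alpha)\neq0$.

{\rm(a)} $\xi_a(k\alpha)\geq0$ for $k>M/2$. In particular
$\xi_a(M\alpha)>0$.

{\rm(b)} There is an integer $m$ with $0<m<M/5$ and $\xi_a(m\alpha)>0$.

{\rm(c)} The set $A$ contains one of the points $a\pm M\alpha$ and one of
the points $a\pm m\alpha$. The line $a+\R\alpha$ contains at least four
points of $A$.
\end{lemma}

\begin{proof}
For $k>M/2$ we have $\xi_a(k\alpha)=\mu_a(k\alpha)\geq0$, which is (a).

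M\"obius inversion of \eqref{eq:1.3} gives
$\xi_a(k\alpha)=\sum_{j\geq1}\mob(j)\mu_a(jk\alpha)$. With $y_d=5d/M$, it
follows that
\begin{align}\label{eq:1.12}
\sum_{k\geq1}\xi_a(k\alpha)\log^+\frac{5k}{M}
=\sum_{d=1}^M\mu_a(d\alpha)\sum_{j\mid d}\mob(j)\log^+\frac{y_d}{j}.
\end{align}
Since $y_d\leq5$ and $\mob(4)=0$, only $j\leq 3$ contributes. So the inner
sum is at least $\phi(y_d)$, where
\[
\phi(y)=\log^+y-\log^+\frac y2-\log^+\frac y3 .
\]
On the intervals $(0,1]$, $[1,2]$, $[2,3]$, $[3,5]$ the function $\phi$
equals $0$, $\log y$, $\log 2$, $\log(6/y)$ respectively. Hence
$\phi\geq0$ on $(0,5]$ and $\phi(5)>0$. As $\mu_a\geq0$ and
$\mu_a(M\alpha)>0$, the quantity \eqref{eq:1.12} is positive.
On the other hand $\sum_k\xi_a(k\alpha)\log(5k/M)=0$ by \eqref{eq:1.11}.
Taking the difference,
\[
\sum_{1\leq k<M/5}\xi_a(k\alpha)\log\frac{M}{5k}>0 .
\]
This proves (b).

The first assertion of (c) follows from \eqref{eq:1.4}. Let
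$b=a\pm M\alpha$ and $a'=a\pm m\alpha$ be the resulting points of $A$, and
measure distances on the line in units of $\alpha$. We have
$\mu_b(M\alpha)>0$, since otherwise Proposition \ref{t1.2} would give
$\mu_a(M\alpha)=0$. So $\xi_b^\alpha\neq0$. Let $M',m'$ be the
corresponding integers at $b$. If $a,a',b$ were the only points of $A$ on
the line, then $M'\leq M+m<6M/5$, and $b$ would have a neighbour in $A$ at
distance $m'<6M/25$. But both $a$ and $a'$ are at distance more than $4M/5$
from $b$. So there is a fourth point.
\end{proof}

\section{Constancy of the defect}\label{s2}

The arguments of this section are elementary and use only the results of
Section \ref{s1}. In Section \ref{s2.1} we give criteria for the defect to
be constant along an affine plane. In Section \ref{s2.2} we apply them to
an extremal plane and obtain Theorem \ref{t0.3}.

\subsection{Regular planes}\label{s2.1}

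By a \emph{plane} we always mean an affine plane $\Pi\subset V$ spanned by
three non-collinear points of $A$. Let $\vec\Pi\subset V$ be the parallel
linear subspace. For any $a\in A$, let $\xi_a^\Pi$ be the restriction of
$\xi_a$ to $\Lambda\cap\vec\Pi$. We call $\Pi$ \emph{regular} if
$\xi_a^\Pi$ is the same for all $a\in A\cap\Pi$.

In this subsection we fix a plane $\Pi$ and put $B=A\cap\Pi$.

\begin{lemma}\label{t2.1}
Let $\alpha\in\Lambda\cap\vec\Pi$ be primitive. Suppose that for each
$w\in(\Lambda\cap\vec\Pi)\setminus\Z\alpha$ the number $\xi_a(w)$ is
independent of $a\in B$. Then $\Pi$ is regular.
\end{lemma}

\begin{proof}
Let $a,b\in B$ with $b-a\notin\R\alpha$, and let $\beta$ be a primitive
vector parallel to $b-a$. By \eqref{eq:1.11} we have $\mu_a(\beta)=0$, so
\eqref{eq:1.6} holds with $v=\beta$. For $0\neq w\in\Z\alpha$, the coset
$w+\Z\beta$ meets $\Z\alpha$ only at $w$. Hence $\xi_a(w)=\xi_b(w)$.
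Two points on a common line parallel to $\alpha$ can be compared through a
point of $B$ outside that line.
\end{proof}

\begin{lemma}\label{t2.2}
Let $a,b\in B$, and suppose that $\xi_a^\Pi$ is supported in $\Z\alpha$ for
a primitive $\alpha\in\Lambda\cap\vec\Pi$. Let $\lambda$ be a linear form
on $\vec\Pi$ with kernel $\R\alpha$, and put $\delta=|\lambda(b-a)|$.
Assume that $\delta>0$ and that

{\rm(i)} $|\lambda(c-b)|\leq2\delta$ for all $c\in B$;

{\rm(ii)} $|\lambda(c-b)|\leq\delta$ for all $c\in B$ on the line through
$a$ and $b$.

\noindent Then $\xi_b^\Pi=\xi_a^\Pi$.
\end{lemma}

\begin{proof}
Write $v=b-a=d\beta$ with $\beta$ primitive and $d>0$. Since $\xi_a$
vanishes on $\Z\beta$, we have $\mu_a(v)=0$, so \eqref{eq:1.6} holds for
this $v$.

We first show that $\xi_b^\beta=0$. Otherwise let $M,m$ be the integers of
Lemma \ref{t1.4} for $(b,\beta)$. By Lemma \ref{t1.4}(c) and (ii),
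$M\leq d$. So \eqref{eq:1.6} with $w=m\beta$ reads
\[
0=\xi_b(m\beta)+\xi_b((d-m)\beta).
\]
The first term is positive. The second is non-negative by
Lemma \ref{t1.4}(a), since $d-m>4M/5$. This is a contradiction.

Next we show that the set
\[
W=\{w\in\Lambda\cap\vec\Pi:\ \xi_b(w)\neq0,\
w\notin\Z\alpha\cup\Z\beta\}
\]
is empty. Suppose it is not. Let $\nu$ be a linear form on $\vec\Pi$ with
kernel $\R\beta$, and let $W_0\subset W$ be the set where $|\nu|$ attains
its minimum on $W$. Take $w\in W_0$, and write $w=k\gamma$ with $\gamma$
primitive and $k>0$. By minimality, $k$ is the least positive integer with
$\xi_b(k\gamma)\neq0$. Lemma \ref{t1.4} for $(b,\gamma)$ gives an integer
$M>5k$ such that one of the points $b\pm M\gamma$ lies in $B$. By (i),
\begin{align}\label{eq:2.1}
0<|\lambda(w)|<\tfrac25\delta\qquad\text{for all } w\in W_0.
\end{align}
Fix $w\in W_0$ and consider the coset $w+\Z v$. The form $\nu$ is constant
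and non-zero on it, and $|\lambda(v)|=\delta$. So the coset misses
$\Z\beta$, and by \eqref{eq:2.1} it misses $\Z\alpha$. Any element of $W$
in the coset belongs to $W_0$, and hence equals $w$ by \eqref{eq:2.1}.
Now \eqref{eq:1.6} reads $0=\xi_b(w)$, a contradiction.

Thus $\xi_b^\Pi$ is supported in $\Z\alpha$. For $0\neq w\in\Z\alpha$,
formula \eqref{eq:1.6} reduces to $\xi_a(w)=\xi_b(w)$.
\end{proof}

\begin{prop}\label{t2.3}
Let $a$ be a vertex of the convex hull of $B$. If $\xi_a^\Pi$ is supported
in $\Z\alpha$ for some primitive $\alpha\in\Lambda\cap\vec\Pi$, then $\Pi$
is regular.
\end{prop}

\begin{proof}
Let $\lambda$ be as in Lemma \ref{t2.2}, and choose $b_1\in B$ maximizing
$|\lambda(b_1-a)|$. The pair $(a,b_1)$ satisfies (i). On the line through
these two points, $B$ has no point beyond $b_1$, by maximality. It has none
beyond $a$, because $a$ is a vertex. So (ii) holds too, and
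$\xi_{b_1}^\Pi=\xi_a^\Pi$.

The function $c\mapsto\lambda(c-a)$ takes one of its two extreme values on
$B$ at $b_1$. Let $b_2\in B$ be a point where it takes the other.
Lemma \ref{t2.2} applies to $(b_1,b_2)$, so $\xi_{b_2}^\Pi=\xi_a^\Pi$.
Finally, given $b\in B$, choose $i\in\{1,2\}$ with $|\lambda(b-b_i)|$
maximal. This number is positive, and
$|\lambda(c-b)|\leq|\lambda(b-b_i)|$ for all $c\in B$.
Lemma \ref{t2.2} applied to $(b_i,b)$ gives $\xi_b^\Pi=\xi_a^\Pi$.
\end{proof}

\subsection{An extremal plane. Proof of Theorem \ref{t0.3}}\label{s2.2}

\begin{prop}\label{t2.4}
If $r\geq3$, every plane is regular.
\end{prop}

\begin{proof}
Fix a Euclidean metric on $V$, and suppose that some plane is not regular.
By \eqref{eq:1.10}, no plane contains $A$. Among the finitely many pairs
consisting of a non-regular plane and a point of $A$ outside it, choose a
pair $(\Pi,z)$ for which the distance $h$ from $z$ to $\Pi$ is minimal. Put
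\[
B=A\cap\Pi,\qquad B'=A\cap(z+\vec\Pi).
\]
For a primitive $\alpha\in\Lambda\cap\vec\Pi$, let $\lambda_\alpha$ be the
scalar product with a unit vector of $\vec\Pi$ orthogonal to $\alpha$.

\smallskip
\emph{Claim.} Let $a\in B$ and $b\in B'$ satisfy
$\xi_a^\alpha\neq\xi_b^\alpha$. Put $s=\lambda_\alpha(a)$ and
$s'=\lambda_\alpha(b)$. Then
\begin{align}\label{eq:2.2}
\begin{split}
&|s-s'|<|s-t|\quad\ \text{for all } t\in\lambda_\alpha(B)\setminus\{s\},\\
&|s-s'|<|s'-t'|\quad\text{for all } t'\in\lambda_\alpha(B')\setminus\{s'\}.
\end{split}
\end{align}

Indeed, one of $\xi_a^\alpha$, $\xi_b^\alpha$ is non-zero. By
Lemma \ref{t1.4}, one of the two distinct parallel lines $a+\R\alpha$,
$b+\R\alpha$ contains at least two points of $A$. So the affine span
$\Sigma$ of these lines is a plane, and it is not regular. Work in the
three-dimensional affine span of $\Pi$ and $z$, and project orthogonally
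along $\alpha$. Use as coordinates $\lambda_\alpha$ and the height above
$\Pi$. Then $\Sigma$ becomes the line through $(s,0)$ and $(s',h)$. A point
$c\in B$ with $\lambda_\alpha(c)=t\neq s$ becomes $(t,0)$, and its distance
from $\Sigma$ is
\[
\frac{h\,|s-t|}{\sqrt{h^2+(s-s')^2}}>0 .
\]
By minimality this distance is at least $h$, which gives the first line of
\eqref{eq:2.2}. The second line follows in the same way from the points
$(t',h)$. This proves the claim.

\smallskip
\emph{Case 1: $\xi_z^\Pi=0$.} Let $P$ be the orthogonal projection of $z$
to $\Pi$. Choose $a\in B$ at maximal distance $R>0$ from $P$. Then $a$ is a
vertex of the convex hull of $B$, and $B$ has diameter at most $2R$. By
Proposition \ref{t2.3} there are linearly independent primitive vectors
$\alpha_1,\alpha_2\in\Lambda\cap\vec\Pi$ with $\xi_a^{\alpha_i}\neq0$.
Lemma \ref{t1.4} provides non-zero vectors $u_i\in\Z\alpha_i$ with
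\[
a+u_i\in B,\qquad |u_i|<\tfrac25R .
\]
Write $P-a=c_1u_1+c_2u_2$. Apply the claim to $a$, $z$ and $\alpha_1$, with
$t=\lambda_{\alpha_1}(a+u_2)$. Since
$\lambda_{\alpha_1}(z-a)=c_2\lambda_{\alpha_1}(u_2)$, we get $|c_2|<1$.
Likewise $|c_1|<1$. Hence $R=|P-a|<\frac45R$, which is absurd.

\smallskip
\emph{Case 2: $\xi_z^\beta\neq0$ for some primitive
$\beta\in\Lambda\cap\vec\Pi$.} Let $\alpha\neq\pm\beta$ be any other
primitive vector of $\Lambda\cap\vec\Pi$. We show that $\xi_a^\alpha$ is
independent of $a\in B$. By Lemma \ref{t2.1}, $\Pi$ will then be regular,
contrary to its choice.

Put $S=\lambda_\alpha(B)$ and $S'=\lambda_\alpha(B')$. The line $z+\R\beta$
contains four points of $B'$ by Lemma \ref{t1.4}(c), so $|S'|\geq4$. By
Proposition \ref{t2.3}, a vertex of the convex hull of $B$ has non-zero
defect in some direction of $\vec\Pi$ other than that of $\alpha$. So
$|S|\geq4$ for the same reason.

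Call $(s,s')\in S\times S'$ \emph{discordant} if there are $a\in B$ over
$s$ and $b\in B'$ over $s'$ with $\xi_a^\alpha\neq\xi_b^\alpha$. For such a
pair, \eqref{eq:2.2} shows that the closed interval with endpoints $s,s'$
contains no element of $S$ other than $s$, and no element of $S'$ other
than $s'$. This has two consequences.
\begin{itemize}
\item[(1)] Each element of $S$ or of $S'$ occurs in at most two discordant
pairs.
\item[(2)] If $s\in S$ is discordant with $s_1'<s_2'$, then $s$ is the
unique element of $S\cap[s_1',s_2']$.
\end{itemize}
By (1), each element of $S$ or $S'$ occurs in a pair that is not
discordant. Hence $c\mapsto\xi_c^\alpha$ is constant on each fibre of
$B\to S$ and of $B'\to S'$. Call its value the \emph{colour} of the
corresponding element. A pair is discordant exactly when its two colours
differ.

Suppose that $s_1,s_2\in S$ have different colours. Every element of $S'$
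is then discordant with $s_1$ or with $s_2$. By (1) and $|S'|\geq4$, the
set $S'$ has exactly four elements, two of the colour of $s_1$ and two of
the colour of $s_2$. Take a third element $s_3\in S$. After exchanging
$s_1$ and $s_2$ if necessary, its colour differs from that of $s_2$. Then
both $s_1$ and $s_3$ are discordant with the two elements of $S'$ that have
the colour of $s_2$. This contradicts (2). So all elements of $S$ have the
same colour, as required.
\end{proof}

\begin{thm}\label{t2.5}
If $r\geq3$, then $\xi_a=\xi_b$ for all $a,b\in A$.
\end{thm}

\begin{proof}
Suppose $\xi_a^\alpha\neq\xi_b^\alpha$ for some primitive $\alpha$, and
say $\xi_a^\alpha\neq0$. By Lemma \ref{t1.4}, the line $a+\R\alpha$
contains a second point $a'\in A$. By \eqref{eq:1.10}, some plane contains
$a$, $a'$ and $b$. This plane is not regular, contradicting
Proposition \ref{t2.4}.
\end{proof}

\section{The Pontryagin classes}\label{s3}

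The defect records only the weights at the fixed components, and not the
characteristic classes of their normal bundles. To control the latter we
use a twisted Witten genus. Section \ref{s3.1} contains the vanishing
argument, which follows \cite{Liu95} and \cite{De02}. In Section \ref{s3.2}
we find a circle to which it applies and finish the proof of
Theorem \ref{t0.1}.

\subsection{A vanishing theorem}\label{s3.1}

Let $t$ be the standard generator of $H^2(BS^1;\Z)$.

\begin{prop}\label{t3.1}
Let $S^1$ act on a cohomology $\CP^n$, denoted $X$, with a lift to $L$.
Suppose that
\begin{align}\label{eq:3.1}
p_1^{S^1}(X)=(n+1)x_{S^1}^2+\gamma t^2\quad\text{in }H^4_{S^1}(X;\Q)
\end{align}
for an integer $\gamma>0$. Then $p(X)=(1+x^2)^{n+1}$.
\end{prop}

\begin{proof}
Put $N=n+1$. On a fixed component $F$, let $a\in\Z$ be the weight of $L$
and let $\pm y_i$ be the Chern roots of $TF\otimes\C$. Give the normal
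bundle the complex structure for which its weights $w_l$ are positive, let
$x_l$ be the corresponding Chern roots, and orient $F$ accordingly.
Restricting \eqref{eq:3.1} to $F$ gives
\begin{align}\label{eq:3.2}
\sum_iy_i^2+\sum_l(x_l+w_lt)^2=N(x+at)^2+\gamma t^2
\end{align}
in $H^*(F;\Q)[t]$. In particular
\begin{align}\label{eq:3.3}
\sum_lw_lx_l=Nax,\qquad \sum_lw_l^2=Na^2+\gamma .
\end{align}

Let $\Omega\subset\C$ be a lattice with Weierstrass function $\sigma$, and
let $f$ be an entire function such that $f/\sigma^N$ is $\Omega$-periodic.
Regarding $t$ as a complex variable, define
\begin{align}\label{eq:3.4}
E(t)=\sum_F\int_Ff(x+at)\prod_i\frac{y_i}{\sigma(y_i)}
\prod_l\frac{1}{\sigma(x_l+w_lt)} .
\end{align}
This function is meromorphic, and its poles lie in $\Q\Omega$.

\smallskip
\emph{Step 1: $E$ is entire.} Let $t_0\in\Q\Omega$. Choose a basis
$\omega_1,\omega_2$ of $\Omega$ with $t_0\in\R\omega_1$ and
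$\mathrm{Im}(\omega_2/\omega_1)>0$. Put $\rho=2\pi i/\omega_1$ and
$q=e^{\rho\omega_2}$. The product formula for $\sigma$ reads
$\sigma(u)=\rho^{-1}e^{\kappa u^2}\theta(\rho u)$, where $\kappa$ is a
constant and
\[
\theta(u)=(e^{u/2}-e^{-u/2})\prod_{m\geq1}
\frac{(1-q^me^u)(1-q^me^{-u})}{(1-q^m)^2}.
\]
Write $f(u)=e^{N\kappa u^2}h(\rho u)$. Then $h(u+2\pi i)=(-1)^Nh(u)$, so
$h(u)=\sum_jc_je^{ju}$, summed over $j\in\frac N2+\Z$. By \eqref{eq:3.2}
the Gaussian factors in \eqref{eq:3.4} combine to
$e^{-\kappa\gamma t^2}$. Hence
\begin{align}\label{eq:3.5}
E(t)=\rho^ne^{-\kappa\gamma t^2}\sum_F\int_Fh(x+a\rho t)
\prod_i\frac{y_i}{\theta(y_i)}\prod_l\frac1{\theta(x_l+w_l\rho t)} .
\end{align}

By Wu's formula, $w_2(X)=Nx$ modulo $2$. So for each $j\in\frac N2+\Z$
there is a spin$^c$ structure with determinant $L^{2j}$, to which the action
of the double cover of $S^1$ lifts. Let $D_j$ be its Dirac operator. Define
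virtual bundles $\Theta_m$ by
\[
\bigotimes_{k\geq1}\mathrm{Sym}_{q^k}(TX\otimes\C-\C^{2n})
=\sum_{m\geq0}\Theta_mq^m .
\]
Expand \eqref{eq:3.5} and apply the Atiyah--Segal--Singer fixed point
formula \cite{AS68} to each term. This gives
\begin{align}\label{eq:3.6}
E(t)=\rho^ne^{-\kappa\gamma t^2}\sum_{j,m}c_jq^m
\ind_{e^{\rho t}}(D_j\otimes\Theta_m).
\end{align}
The expansion converges locally uniformly in the strip
$|\mathrm{Re}(\rho t)|<-\log|q|/\max w_l$, away from the discrete set
where some $e^{w_l\rho t}$ equals $1$. In particular it converges uniformly
on a small circle around $t_0$. Each index in \eqref{eq:3.6} is a Laurent
polynomial in $e^{\rho t/2}$. By the maximum principle the series converges
uniformly on the enclosed disc, and $E$ is holomorphic at $t_0$.

Taking $t_0=0$ and using the ordinary index theorem, we also obtain
\begin{align}\label{eq:3.7}
E(0)=\rho^n\int_Xh(x)\prod_{i=1}^n\frac{z_i}{\theta(z_i)},
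\end{align}
where $\pm z_i$ are the Chern roots of $TX\otimes\C$.

\smallskip
\emph{Step 2: $E=0$.} Let $\omega\in2\Omega$ have quasi-period $\eta$.
For $w\in\Z$,
\[
\sigma(u+w\omega)=\exp\big(\eta(wu+w^2\omega/2)\big)\,\sigma(u),
\]
and $f$ transforms by the $N$-th power of this factor. Under
$t\mapsto t+\omega$, the integrand in \eqref{eq:3.4} is therefore
multiplied by the exponential of
\[
\eta\Big(Nax-\sum_lw_lx_l\Big)
+\eta\Big(Na^2-\sum_lw_l^2\Big)\Big(t+\frac\omega2\Big).
\]
By \eqref{eq:3.3} this equals $-\gamma\eta(t+\omega/2)$ on every component.
So $E\sigma^\gamma$ is entire and $2\Omega$-periodic. It vanishes at $0$
because $\gamma>0$. Hence $E=0$.

\smallskip
\emph{Step 3: the Pontryagin classes.} Take $\omega_1=2\pi i$ and
$\omega_2=2\pi i\tau$, so that $\rho=1$. For $k\in\frac N2+\Z$ with
$|k|<N/2$, put
\[
h(u)=\sum_{l\in\Z}(-1)^{Nl}q^{l(k+Nl/2)}e^{(k+Nl)u}.
\]
We have $\theta(u+\omega_2)=-e^{-u-\pi i\tau}\theta(u)$ and
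$h(u+\omega_2)=(-e^{-u-\pi i\tau})^Nh(u)$. Thus
$f(u)=e^{N\kappa u^2}h(u)$ is admissible in \eqref{eq:3.4}, and
\eqref{eq:3.7} vanishes for all $\tau$. The exponent $l(k+Nl/2)$ is positive
for $l\neq0$. Letting $q\to0$, we find
\[
\chi(k):=\int_Xe^{kx}\hA(X)=0\qquad\text{for }
k=-\tfrac{n-1}2,\ -\tfrac{n-3}2,\ \dots,\ \tfrac{n-1}2 .
\]
The polynomial $\chi$ has degree $n$ and leading coefficient $1/n!$, so it
is determined by these $n$ roots. It therefore equals
$\binom{k+(n-1)/2}{n}$, the corresponding polynomial of $\CP^n$. Comparing
coefficients gives $\hA(X)=\big(\frac{x/2}{\sinh(x/2)}\big)^{n+1}$.
The coefficient of $p_i$ in the $i$-th $\hA$-polynomial is non-zero, so
$\hA(X)$ determines the rational Pontryagin classes. Since $H^*(X;\Z)$ is
torsion free, $p(X)=(1+x^2)^{n+1}$.
\end{proof}

\subsection{Proofs of Theorems \ref{t0.4} and \ref{t0.1}}\label{s3.2}

We return to an effective action of $T$, with $r\geq2$. By \eqref{eq:1.10}
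we have $|A|\geq3$, so $n\geq2$. The $H^*(BT;\Q)$-module $H_T^*(X;\Q)$ is
free on $1,x_T,\dots,x_T^n$. Hence
\begin{align}\label{eq:3.8}
p_1^T(X)=s\,x_T^2+\ell\,x_T+Q,\qquad
s\in\Q,\quad \ell\in\Lambda\otimes\Q,\quad Q\in H^4(BT;\Q),
\end{align}
and $p_1(X)=s\,x^2$. Restricting \eqref{eq:3.8} to a point of $F_a$ gives
\begin{align}\label{eq:3.9}
s\,a^2+\ell\,a+Q=\sum_{\pm v}m_a(v)\,v^2 .
\end{align}

\begin{thm}\label{t3.2}
If $r\geq2$ and $s=n+1$, then $p(X)=(1+x^2)^{n+1}$.
\end{thm}

\begin{proof}
Complete the square to write $p_1^T(X)=(n+1)(x_T-b)^2+\Gamma$, with
$b\in\Lambda\otimes\Q$ and $\Gamma\in H^4(BT;\Q)$. Fix $a\in A$. Since
$r\geq2$, there is a circle in $T$ whose restriction map
$\lambda:\Lambda\to\Z$, extended $\Q$-linearly, satisfies $\lambda(a-b)=0$.
Restrict the action to this circle, and twist the lift to $L$ by the
character $e^{-a}$. Then $x_T-b$ restricts to the new class $x_{S^1}$, and
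$\Gamma$ restricts to $\gamma t^2$ for some $\gamma\in\Q$. By
\eqref{eq:3.9},
\[
\gamma=\sum_{\pm v}m_a(v)\lambda(v)^2 .
\]
This is a positive integer, because the weights at $F_a$ span $V$ and
$\lambda\neq0$. Proposition \ref{t3.1} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t0.1}]
By \eqref{eq:1.2} and \eqref{eq:3.9}, for each $a\in A$,
\[
\sum_{\pm v}\xi_a(v)v^2=\sum_{c\in A}n_c(a-c)^2-(s\,a^2+\ell\,a+Q)
=(n+1-s)\,a^2+\ell'a+Q',
\]
where $\ell'$ and $Q'$ do not depend on $a$. By Theorem \ref{t2.5}, the
left side does not depend on $a$ either. Subtract the identities for two
distinct points $a,b\in A$ and divide by $a-b$ in the polynomial ring
$H^*(BT;\Q)$. This gives
\[
(n+1-s)(a+b)+\ell'=0 .
\]
Replacing $b$ by a third point of $A$ shows that $s=n+1$.
Theorem \ref{t3.2} finishes the proof.
\end{proof}

\begin{rem}\label{t3.3}
The last proof uses only $r\geq2$ and the constancy of $\xi_a$. If $r=2$,
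then $V$ is the only plane. By Proposition \ref{t2.3} and
Lemma \ref{t1.4}(c), formula \eqref{eq:0.1} therefore holds for every
effective $T^2$-action such that some vertex of the convex hull of $A$ lies
on at most one line containing four or more points of $A$. Our argument
leaves the remaining $T^2$-actions open, because Proposition \ref{t2.4}
requires a point outside the plane.
\end{rem}

\end{document}
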